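# On closed embeddings and intersections of integral canonical models of Shimura varieties of Hodge type

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** To a Shimura variety of Hodge type inside a Siegel modular variety we attach the discriminant $D$ of the trace form on its integral Lie algebra. We prove that its integral canonical models of level $N\ge 3$ are closed subschemes of the Siegel moduli scheme as soon as $N^2\ge 2D$. We also prove that two such models intersect smoothly over $\mathbb Z$ at every prime $p>D_1D_2$. Both bounds are best possible. The second one extends a bound of Gross and Zagier from singular moduli to all special subvarieties. As applications, we get a version for Shimura varieties of abelian type, and a bound, linear in the discriminant, for the primes of bad reduction of CM curves of any genus.

## 1. Introduction

Let $p$ be a prime, let $\mathbb F$ be an algebraic closure of $\mathbb F_p$, let $W$ be its ring of Witt vectors, and let $B:=W[\frac1p]$.

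Vasiu studied the integral canonical models of compact Shimura varieties of Hodge type with factors of $A_n$, $B_n$, $C_n$, or $D_n^{\mathbb R}$ type. He showed that they are closed subschemes of Siegel moduli schemes in the limit over all levels prime to $p$ (see [Va2, Thm. 1.5 (f) and Cor. 6.4 (c)]). Xu proved this for all Shimura varieties of Hodge type, and for sufficiently small finite levels (see [Xu]). Those levels come from a noetherian argument and are not specified. We have two goals:

**(a)** to find from which level on one has a closed embedding;

**(b)** below that level, and also for two different Shimura varieties, to bound the primes at which there are intersection points that do not come from characteristic $0$.

One integer attached to the Shimura variety answers both questions.

**1.1. Shimura varieties of Hodge type at level $N$.** Let $L$ be a free $\mathbb Z$-module of rank $2d$ with a perfect alternating form $\psi$, and let $V:=L\otimes\mathbb Q$. Let $(G,X)$ be a Shimura pair embedded in the Siegel pair of $(V,\psi)$. Let $G^{\rm gen}$ be the smallest subgroup of $G$ through which all elements of $X$ factor; it is the generic Mumford–Tate group.

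Let $\mathcal M$ be the stack over $\mathbb Z$ of principally polarized abelian schemes of relative dimension $d$. We fix an integer $N\ge 3$ prime to $p$. Let $\mathcal M_N$ be the moduli scheme over $\mathbb Z[\frac1N]$ of such abelian schemes with a level-$N$ symplectic similitude structure. Let
$$K(N):=\{g\in G(\mathbb A_f)\cap \mathbf{GL}(L\otimes\widehat{\mathbb Z})\mid g\equiv 1 \bmod N\}.$$
We view the canonical model ${\rm Sh}_{K(N)}(G,X)$ as a $\mathbb Q$-scheme. Let $\mathcal N$ be the normalization of $\mathcal M_N$ in it. The morphism $\mathcal N\to\mathcal M_N$ is finite. The good reduction condition of [Va2] is:

**(\*)** *The schematic closure of $G$ in $\mathbf{GL}(L\otimes\mathbb Z_{(p)})$ is reductive.*

Under (\*), the localization of $\mathcal N$ at a prime $v\mid p$ of the reflex field is the integral canonical model of level $K(N)$ over $O_{(v)}$.

**1.2. Definition.** Let $e_1,\dots,e_n$ be a basis of the lattice ${\rm Lie}(G)\cap\mathfrak{sp}(L)$. The *discriminant* of $G$ is
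$$D=D(G):=\big|\det({\rm Tr}(e_ie_j))\big|.$$
It is a positive integer, as $G$ is reductive.

**1.3. Basic Theorem.** *The following five properties hold.*

**(a)** *If (\*) holds and $N^2\ge 2D$, then $\mathcal N\to\mathcal M_N$ is a closed embedding over $\mathbb Z_{(p)}$.*

**(b)** *If (\*) holds and $pN^2>D^2$, then $\mathcal N\times_{\mathcal M_N}\mathcal N$ is smooth over $\mathbb Z$ at all its points of characteristic $p$. In this case $\mathcal N\to\mathcal M_N$ is a closed embedding over $\mathbb Z_{(p)}$ if and only if it is so over $\mathbb Q$.*

**(c)** *Let $(G_i,X_i)$, $1\le i\le r$, be pairs as above that satisfy (\*), with models $\mathcal N_i$ and discriminants $D_i$. If $p>D_1\cdots D_r$, then $\mathcal N_1\times_{\mathcal M}\cdots\times_{\mathcal M}\mathcal N_r$ is smooth over $\mathbb Z$ at all its points of characteristic $p$.*

**(d)** *The integer $D$ is even. If $G=G^{\rm gen}$ and $p\nmid D$, then (\*) holds. Thus for generic Mumford–Tate groups the assumption (\*) can be omitted from (c).*

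**(e)** *The bounds in (a) and (c) are best possible. For $p=3$ and each $N\ge5$ prime to $6$, there is a pair that satisfies (\*) and $N^2=2D-3$, for which the conclusion of (a) fails. For each prime $p\equiv3 \bmod 4$ with $p>3$, there are two pairs that satisfy (\*) and $p=D_1D_2-1$, for which the conclusion of (c) fails.*

As discriminants are even, the cases in (e) are the first ones that (a) and (c) do not cover. Part (a) includes $p=2$, and its level does not depend on $p$. It implies the closed embedding into $\mathcal M_{N,O_{(v)}}$, and thus the hyperspecial results of [Va2] and [Xu] recalled above. The paper [Xu] also treats certain parahoric levels, which we do not consider.

The model for (c) is the theorem of Gross and Zagier on the primes that divide a difference of singular moduli [GZ]. Bounds of this kind are known for modular correspondences [GK], and for CM points against products in dimensions $2$ and $3$ (see [GL] and [KLL]). Those proofs use the positivity of the Rosati involution. We instead attach to each intersection point in characteristic $p$ the integer
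$$\delta=D_1D_2\prod_j\sin^2\theta_j,$$
where the $\theta_j$ are the non-zero angles between the two Lie algebras. We show that the intersection is smooth at this point if $p\nmid2\delta$. For two CM elliptic curves, $\delta$ has the familiar form $D_1D_2-x^2$.

The angles are defined thanks to two recent preprints of OpenAI, [OA1] and [OA2], combined with theorems of Milne; see [Mi3] for an account. In particular, [OA2] settles [Va2, Conj. 1.2]. Parts (a) to (c) depend on these results, which are stated in Subsection 2.3.

Several other ideas are borrowed. The projector onto ${\rm Lie}(G)$ and the use of perfect trace forms come from [Va1] and [Va2, Prop. 4.2]. Xu points out that her theorem would follow from the Hodge conjecture together with the equality of homological and numerical equivalence. Measuring a subgroup by the top exterior power of its Lie algebra follows [EMV]. Proposition 3.1 adapts the classical inequality for covolumes of sums and intersections of Euclidean lattices (cf. [Gr]).

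We do not know whether the bound in (b) is optimal, and we prove nothing for Shimura varieties of exceptional type.

**1.4. On contents.** Section 2 states the results we quote. Section 3 studies discriminants. Section 4 gives a crystalline criterion for the smoothness of an intersection. Section 5 proves Theorem 1.3. Section 6 contains the applications.

## 2. Preliminaries

**2.1. Notations and conventions.** Let $\Lambda$ be a free module over a local ring, endowed with a perfect alternating form. A Lagrangian direct summand $F$ defines a filtration
$$\mathfrak{sp}(\Lambda)={\rm Fil}^{-1}\supset{\rm Fil}^0\supset{\rm Fil}^1\supset{\rm Fil}^2=0.$$
Here ${\rm Fil}^0$ is the stabilizer of $F$, and ${\rm Fil}^1$ consists of the elements that induce $0$ on both $F$ and $\Lambda/F$.

A *grading* of $F$ is an element $\xi\in{\rm Fil}^0$ that induces $1$ on $F$ and $-1$ on $\Lambda/F$. Gradings exist, satisfy $\xi^2=1$, and form a coset of ${\rm Fil}^1$. Suppose $2$ is a unit. Then ${\rm ad}(\xi)$ is diagonalizable, and its eigenspace for $2a$ is a complement of ${\rm Fil}^{a+1}$ in ${\rm Fil}^a$. A Lie subalgebra that contains $\xi$ is the direct sum of its intersections with these eigenspaces.

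Let $I_n$ be the space of $G$-invariant tensors in ${\rm End}(V)^{\otimes n}$. For large $n$, the group $G$ is the fixer of $I_n$, cf. [De2, Prop. 3.1]. Each $t\in I_n$ defines an absolute Hodge cycle on the abelian varieties parametrized by $\mathcal N_{\mathbb Q}$. We identify ${\rm End}(V)$ with ${\rm End}(V^\vee)$ by transposition.

Let $k$ be $\mathbb C$ or $\mathbb F$, and let $A$ be a principally polarized abelian variety over $k$. For a prime $l\ne{\rm char}(k)$, let $H_l:=H^1_{\text{ét}}(A,\mathbb Z_l)$. If $k=\mathbb F$, let $H_p:=M:=H^1_{\rm crys}(A/W)$, with Frobenius $\phi$. The spaces $H_l\otimes\mathbb Q$, for all primes $l$, are called the *realizations*.

If $A$ comes from $y\in\mathcal N(k)$, then we have symplectic similitudes $\eta_l:L^\vee\otimes\mathbb Z_l\to H_l$ for $l\neq{\rm char}(k)$, well defined up to $K(N)$. If $y_1$ and $y_2$ have the same image in $\mathcal M_N(k)$, then
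$$\eta_{2,l}=\eta_{1,l}\circ g_l,\qquad g_l\in\mathbf{GSp}(L\otimes\mathbb Z_l),\quad g_l\equiv1\bmod N.\tag{1}$$

**2.2. Integral canonical models.** We assume (\*). Then $\mathcal N$ is smooth over $\mathbb Z_{(p)}$, and the following hold for each $y\in\mathcal N(\mathbb F)$. See [Ki1, Subsects. 1.4, 1.5, and 2.3] and [Ki2, Subsects. 1.1 and 1.3], and see [KM] for $p=2$; compare [Va2, Subsect. 2.5].

**(a)** The completion $\widehat{\mathcal N}_y$ of $\mathcal N_W$ at $y$ is a closed formal subscheme of the deformation space of the principally polarized abelian variety $A$.

**(b)** For $t\in I_n$, the crystalline realization of the corresponding Hodge cycle on a lift of $y$ depends only on $y$. There is a symplectic similitude $\eta_p:L^\vee\otimes W\to M$ that takes each $t$ to its crystalline realization. Let $\mathcal G\subset\mathbf{GL}(M)$ be the resulting reductive group scheme.

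**(c)** The closed formal subscheme $\widehat{\mathcal N}_y$ depends only on these crystalline tensors.

**(d)** If $p>2$, then a principally polarized lift of $A$ to $W$ belongs to $\widehat{\mathcal N}_y$ if and only if its Hodge filtration is split by a cocharacter of $\mathcal G$.

By (a), the finite morphism $\mathcal N\to\mathcal M_N$ is unramified over $\mathbb Z_{(p)}$. Thus over $\mathbb Z_{(p)}$ the diagonal of $\mathcal N\times_{\mathcal M_N}\mathcal N$ is open and closed. The morphism is a closed embedding if and only if the complement of this diagonal has no $\mathbb C$-valued and no $\mathbb F$-valued point.

**2.3. Algebraic cycles.** We use the following two theorems.

**(a)** Consider an abelian variety over $\overline{\mathbb Q}$ with good reduction $A$ at a place over $p$, and a Hodge class on it. There is one algebraic cycle on $A$, with rational coefficients, that represents the specialization of this class in all realizations, the crystalline one included (see [OA2]).

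**(b)** For abelian varieties over finite fields, the standard conjecture of Hodge type holds. So does the full Tate conjecture: the order of each pole of the zeta function at $q^{-r}$ is the rank of the group of cycles of codimension $r$ modulo numerical equivalence. These follow from [OA1] by [Mi1] and [Mi2]; see [Mi3, Thms. 3.1 and 3.6].

By (b) and [KaM], in each realization the algebraic classes span the relevant generalized eigenspaces of Frobenius. The Poincaré pairing is perfect on these. Thus homological equivalence equals numerical equivalence in each realization.

For a realization $H$, the polarization identifies ${\rm End}(H)^{\otimes n}$ with the Künneth summand $H^{\otimes 2n}(n)$ of $H^{2n}(A^{2n})(n)$. Let $C_n(A)$ be the $\mathbb Q$-vector space of algebraic classes (if $k=\mathbb F$) or of Hodge classes (if $k=\mathbb C$) in this summand.

The summand is primitive for the product polarization. Up to a non-zero rational constant, its Lefschetz form is the $n$-th tensor power $\beta_n$ of the form ${\rm Tr}(xy^*)$, where $*$ is the symplectic adjoint. From (b), or from the Hodge–Riemann relations if $k=\mathbb C$, we get:

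**(c)** On $C_n(A)$ the form $\beta_n$ has rational values, is independent of the realization, and is definite. In particular, $C_n(A)\otimes\mathbb Q_l$ injects into the $l$-adic realization for $l\ne{\rm char}(k)$.

Let $y\in\mathcal N(k)$; if $k=\mathbb F$, we assume (\*). Each $\mathbb F$-valued point of $\mathcal N$ is a specialization of a $\overline{\mathbb Q}$-valued point. Hence (a), or [De2] if $k=\mathbb C$, gives:

**(d)** Each $t\in I_n$ defines a class $t_y\in C_n(A)$ whose realization at each prime $l$, including $p$, is $\eta_l(t)$.

**2.4. Lemma.** *Let $R$ be a complete, local, noetherian $W$-algebra with residue field $\mathbb F$. Suppose that for each $m\ge1$, every $W$-homomorphism $R\to W/p^m$ lifts to $W/p^{m+1}$. Then $R$ is a power series ring over $W$.*

*Proof:* Write $R=W[[t_1,\dots,t_n]]/J$ with $n$ minimal, and let $f\in J$. The constant and linear coefficients of $f$ are divisible by $p$. Hence for $a\in(pW)^n$, $c\in W^n$, and $m\ge1$ we have $f(a)\equiv0\bmod p$ and
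$$f(a+p^mc)\equiv f(a)\bmod p^{m+1}.$$
If $J$ vanishes at $a$ modulo $p^m$, then by hypothesis it vanishes at some $a+p^mc$ modulo $p^{m+1}$. It therefore vanishes at $a$ modulo $p^{m+1}$. By induction, $J$ vanishes on $(pW)^n$. Thus $J=0$. $\square$

## 3. Discriminants

Let $A$ be as in Subsection 2.1. The trace form identifies ${\rm End}(\mathfrak{sp}(H))$ with $\mathfrak{sp}(H)^{\otimes2}$. Let $\mathcal R$ be the set of elements of $C_2(A)$ that lie in this subspace. It is a finite dimensional $\mathbb Q$-algebra that acts faithfully in each realization. It is stable under the adjoint $a\mapsto a^\dagger$ for the trace form.

We have ${\rm Tr}(a^\dagger b)=\beta_2(a,b)$. By 2.3 (c), this is a positive definite form on $\mathcal R$, and the characteristic polynomial of an element of $\mathcal R$ is rational and independent of the realization. Left multiplication represents $\mathcal R$ faithfully on the Euclidean space $\mathcal R\otimes\mathbb R$, and there $\dagger$ becomes the Euclidean adjoint.

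A *projector* is an idempotent $\pi\in\mathcal R$ with $\pi^\dagger=\pi$. Let $\Lambda_l(\pi)$ be the intersection of its image with $\mathfrak{sp}(H_l)$. The trace form on this lattice is integral and has non-zero discriminant. We say that $\pi$ has *discriminant* $D(\pi)\in\mathbb N$ if
$$v_l(D(\pi))=v_l({\rm disc}\,\Lambda_l(\pi))\quad\text{for all primes }l.$$
The zero lattice has discriminant $1$.

The orthogonal projection of $\mathfrak{sp}(V)$ onto ${\rm Lie}(G)\cap\mathfrak{sp}(V)$ is $G$-invariant. Thus a point $y$ as in 2.3 (d) defines a projector $\pi_y$. The isomorphisms $\eta_l$ show that
$$D(\pi_y)=D(G).\tag{2}$$

**3.1. Proposition.** *Let $\pi_1,\pi_2$ be projectors that have discriminants $D_1,D_2$. Let*
$$\mathfrak h_l:=\Lambda_l(\pi_1)\cap\Lambda_l(\pi_2),\qquad \mathfrak s_l:=\Lambda_l(\pi_1)+\Lambda_l(\pi_2).$$
*There is an integer $\delta$ with $1\le\delta\le D_1D_2$ such that for all primes $l$ we have*
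$$v_l(\delta)=v_l({\rm disc}\,\mathfrak h_l)+v_l({\rm disc}\,\mathfrak s_l).\tag{3}$$
*Moreover, there is a projector $\pi_\cap$ with $\Lambda_l(\pi_\cap)=\mathfrak h_l$ for all $l$. It has a discriminant, which divides $\delta$.*

*Proof:* The element $\pi_1+\pi_2$ is self-adjoint, hence semisimple. Let $\pi_\cap$ and $1-\pi_+$ be its spectral projectors for the eigenvalues $2$ and $0$. They are polynomials in $\pi_1+\pi_2$ with rational coefficients.

In the Euclidean representation, $\pi_\cap$ and $\pi_+$ project onto the intersection and the sum of the images of $\pi_1$ and $\pi_2$. Thus $\pi_i\pi_\cap=\pi_\cap$ and $\pi_+\pi_i=\pi_i$ in $\mathcal R$. These identities and the spectral definition show that the same description holds in each realization. In particular, $\mathfrak h_l$ and $\mathfrak s_l$ have non-zero discriminants.

The Euclidean representation also shows that the eigenvalues of $1-\pi_1\pi_2\pi_1+\pi_\cap$ lie in $(0,1]$. Hence its determinant $s$ on $\mathfrak{sp}(H)$ is a rational number in $(0,1]$, independent of the realization $H$. Let $\delta:=D_1D_2s$.

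Fix $l$. Let $\Lambda_i'$ be the orthogonal projection of $\Lambda_l(\pi_i)$ to the rational orthogonal complement of $\mathfrak h_l$. The projection of $\mathfrak s_l$ is $\Lambda_1'\oplus\Lambda_2'$. As $\mathfrak h_l$ is saturated, we have up to units
$${\rm disc}\,\Lambda_l(\pi_i)={\rm disc}\,\mathfrak h_l\cdot{\rm disc}\,\Lambda_i',\qquad {\rm disc}\,\mathfrak s_l={\rm disc}\,\mathfrak h_l\cdot{\rm disc}(\Lambda_1'\oplus\Lambda_2').$$
The Gram determinant of $\Lambda_1'\oplus\Lambda_2'$ has the form
$$\det\begin{pmatrix}Q_1&P\\P^t&Q_2\end{pmatrix}=\det Q_1\cdot\det Q_2\cdot\det(1-Q_1^{-1}PQ_2^{-1}P^t).$$
The matrix $Q_1^{-1}PQ_2^{-1}P^t$ represents $\pi_1\pi_2$ on $\Lambda_1'\otimes\mathbb Q$, so the last factor is $s$. This proves (3). The right side of (3) is a sum of non-negative terms. Hence $\delta$ is an integer, and $D(\pi_\cap)$ exists and divides it. $\square$

In the next two lemmas, $y_1,y_2\in\mathcal N(k)$ have the same image in $\mathcal M_N(k)$. If $k=\mathbb F$, we assume (\*).

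**3.2. Lemma.** *If $\pi_{y_1}=\pi_{y_2}$, then $y_1=y_2$.*

*Proof:* We first show that $t_{y_1}=t_{y_2}$ for all $t\in I_n$. The elements $g_l$ of (1) normalize ${\rm Lie}(G)\otimes\mathbb Q_l$. Thus they normalize $G_{\mathbb Q_l}$ and preserve $I_n\otimes\mathbb Q_l$. By 2.3 (c), the two maps $c_i:I_n\to C_n(A)$, $t\mapsto t_{y_i}$, have the same image.

Each $c_i$ takes the lattice $I_n\cap{\rm End}(L)^{\otimes n}$ onto the set of classes in this image that are integral in all realizations. Therefore $\gamma:=c_1^{-1}c_2$ is an isometry of a definite lattice, and it has finite order. It acts $l$-adically as $g_l$, so $\gamma\equiv1\bmod N$. As $N\ge3$, Minkowski's lemma gives $\gamma=1$.

Let $k=\mathbb C$. Taking $n$ large, we get $(g_l)_l\in K(N)$. Thus $y_1$ and $y_2$ lift to points of the infinite level Shimura variety that have the same image in the Siegel tower.

Let $\tau_i$ be the embedding of the reflex field over which $y_i$ lies, and let $\{\mu\}$ be the class of the Hodge cocharacters of $X$. The de Rham cohomology of $A$, with its tensors and its filtration, determines the class $\tau_i\{\mu\}$. Hence $\tau_1\{\mu\}=\tau_2\{\mu\}$, and so $\tau_1=\tau_2$. Over a fixed embedding, the map of infinite level towers is injective, cf. [De1, Prop. 1.15]. Thus $y_1=y_2$.

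Let $k=\mathbb F$. The crystalline tensors of $y_1$ and $y_2$ agree. By 2.2 (c), the two points lift to points $z_1,z_2\in\mathcal N(W)$ with the same image in $\mathcal M_N(W)$. The $l$-adic tensors of $z_1$ and $z_2$ agree, as this holds on the special fibre. After choosing an embedding $B\hookrightarrow\mathbb C$, the previous case gives $z_1=z_2$. $\square$

**3.3. Lemma.** *If $N^2\ge2D$, then $\pi_{y_1}=\pi_{y_2}$.*

*Proof:* Let $e_1,\dots,e_n$ be as in Definition 1.2. We endow $\bigwedge^n\mathfrak{sp}(L)$ with the integral form
$$\langle x_1\wedge\dots\wedge x_n,\;x'_1\wedge\dots\wedge x'_n\rangle:=\det({\rm Tr}(x_ix'_j)).$$
Under antisymmetrization, this form is a rational multiple of $\beta_n$. The vector $w:=e_1\wedge\dots\wedge e_n$ is fixed by $G$, and $\langle w,w\rangle=\pm D$. The rational number $x:=\langle w_{y_1},w_{y_2}\rangle$ is integral in every realization, so $x\in\mathbb Z$.

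Consider the regular function $f(g):=\langle w,gw\rangle$ on the smooth group scheme $\mathbf{GSp}(L)$ over $\mathbb Z$. Its differential at the identity is zero, because the form is symmetric and invariant. Thus $f-f(1)$ lies in the square of the augmentation ideal. For $l\mid N$ we have $x=f(g_l)$. From (1) we get
$$x\equiv\langle w,w\rangle\bmod N^2.$$

The form is definite on $C_n(A)$, so $|x|\le D$. If $|x|<D$, then $0<|x-\langle w,w\rangle|<2D\le N^2$, which contradicts the congruence. Hence $|x|=D$, and $w_{y_1}=\pm w_{y_2}$ by the equality case of the Cauchy–Schwarz inequality. Thus the two projectors have the same image, and they are equal. $\square$

## 4. Lifts of the Hodge filtration

In this section $p>2$ and $k=\mathbb F$. Let $\mathfrak a:=\mathfrak{sp}(M)$. Frobenius acts on $\mathfrak a[\frac1p]$ by conjugation.

**4.1. Definitions.** A *lift of order $m$* is a Lagrangian direct summand of $M/p^m$ that lifts the Hodge filtration of $M/p$. By Grothendieck–Messing theory, these correspond to the principally polarized lifts of $A$ to $W/p^m$.

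A *Lie lattice* is a Lie subalgebra $\mathfrak g$ of $\mathfrak a$ which is a direct summand and for which $\mathfrak g[\frac1p]$ is stable under $\phi$. Let $\mathcal D_m(\mathfrak g)$ be the set of lifts of order $m$ that have a grading in $\mathfrak g/p^m$. We call $\mathfrak g$ *unobstructed* if $\mathcal D_1(\mathfrak g)$ is non-empty and all the maps $\mathcal D_{m+1}(\mathfrak g)\to\mathcal D_m(\mathfrak g)$ are surjective.

The set $\mathcal D_{m+1}(\mathfrak g)$ is stable under $1+p^m\mathfrak g$. If $\xi,\xi'$ are gradings of lifts $F,F'$ of order $m+1$, then
$$\xi'-\xi=p^mu\quad\Longrightarrow\quad F'=(1+\tfrac12p^mu)F.\tag{4}$$
Indeed, $\frac12(1+\xi')$ maps $F$ onto $F'$, and it agrees with $1+\frac12p^mu$ on $F$.

**4.2. Lemma.** *We assume (\*). Let $y\in\mathcal N(\mathbb F)$ and $\mathfrak g:=\Lambda_p(\pi_y)={\rm Lie}(\mathcal G)\cap\mathfrak a$. Then $\widehat{\mathcal N}_y(W/p^m)=\mathcal D_m(\mathfrak g)$ for all $m$, and $\mathfrak g$ is unobstructed.*

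*Proof:* A point of $\widehat{\mathcal N}_y(W/p^m)$ lifts to $W$. By 2.2 (d), the filtration of the lift is split by a cocharacter $\mu$ of $\mathcal G$ with weights $0$ and $1$. Then $2\,d\mu(1)-1\in\mathfrak g$ is a grading. This gives one inclusion.

We prove the other one by induction on $m$; the case $m=1$ is clear. Let $F'\in\mathcal D_{m+1}(\mathfrak g)$. By induction and smoothness, there is $F\in\widehat{\mathcal N}_y(W/p^{m+1})$ congruent to $F'$ modulo $p^m$. Let $\xi,\xi'\in\mathfrak g/p^{m+1}$ be gradings of $F,F'$. Modulo $p^m$, their difference lies in $(\mathfrak g/p^m)\cap{\rm Fil}^1$.

As $\mathfrak g/p^{m+1}$ is graded by $\xi$, this difference lifts to $(\mathfrak g/p^{m+1})\cap{\rm Fil}^1$. After changing $\xi$, we can thus assume that $\xi'-\xi=p^mu$ with $u\in\mathfrak g$. The element $1+\frac12p^mu$ modulo $p^{m+1}$ lifts to $\mathcal G(W)$. From (4) and 2.2 (d) we get $F'\in\widehat{\mathcal N}_y(W/p^{m+1})$. The last assertion follows from the smoothness of $\mathcal N$. $\square$

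**4.3. Theorem.** *Let $\mathfrak g,\mathfrak g'$ be unobstructed Lie lattices. Suppose the trace form is perfect on both $\mathfrak h:=\mathfrak g\cap\mathfrak g'$ and $\mathfrak s:=\mathfrak g+\mathfrak g'$. Then $\mathcal D_m(\mathfrak h)=\mathcal D_m(\mathfrak g)\cap\mathcal D_m(\mathfrak g')$ for all $m$, and $\mathfrak h$ is unobstructed.*

*Proof:* There are four steps.

**Step 1.** The hypothesis gives decompositions
$$\mathfrak a=\mathfrak s\oplus\mathfrak s^\perp,\qquad \mathfrak g'=\mathfrak h\oplus(\mathfrak g'\cap\mathfrak h^\perp),\qquad\mathfrak s=\mathfrak g\oplus(\mathfrak g'\cap\mathfrak h^\perp).$$
In particular, $\mathfrak s$ is a direct summand and $(\mathfrak g/p^m)\cap(\mathfrak g'/p^m)=\mathfrak h/p^m$. The resulting projections $\rho$ and $\rho'$ of $\mathfrak a$ onto $\mathfrak g$ and $\mathfrak g'\cap\mathfrak h^\perp$ commute with $\phi$.

Choose a Lagrangian decomposition $M=F^1\oplus F^0$ such that $F^1$ lifts the Hodge filtration. Then $\phi$ is the composite of $p1_{F^1}\oplus1_{F^0}$ with a semilinear automorphism of $M$. Therefore ${\rm Fil}^a(\mathfrak a/p)$ is the image of $\{x\in\mathfrak a\mid\phi(x)\in p^a\mathfrak a\}$. It follows that $\rho$ and $\rho'$ preserve ${\rm Fil}^a(\mathfrak a/p)$. As $\rho+\rho'$ is the identity on $\mathfrak s$, we get
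$$(\mathfrak s/p)\cap{\rm Fil}^a=(\mathfrak g/p)\cap{\rm Fil}^a+(\mathfrak g'/p)\cap{\rm Fil}^a.\tag{5}$$

**Step 2.** Let $F\in\mathcal D_m(\mathfrak g)\cap\mathcal D_m(\mathfrak g')$. For the filtration defined by $F$, let
$$S^a:=(\mathfrak g/p^m)\cap{\rm Fil}^a+(\mathfrak g'/p^m)\cap{\rm Fil}^a.$$
We check that $(\mathfrak s/p^m)\cap{\rm Fil}^1=S^1$. Each of $\mathfrak g/p^m$ and $\mathfrak g'/p^m$ contains a grading of $F$. From this and (5), the module $S^a$ maps onto $(\mathfrak s/p)\cap{\rm Fil}^a$.

Choose a basis of $\mathfrak s/p$ adapted to the induced filtration, and lift each basis vector of degree $a$ to $S^a$. This gives a basis of $\mathfrak s/p^m$. Its vectors of degree $a$ map to part of a basis of ${\rm Fil}^a/{\rm Fil}^{a+1}$, since they do so modulo $p$. Thus an element of $(\mathfrak s/p^m)\cap{\rm Fil}^1$ has zero coefficients in degree $-1$, and then also in degree $0$. It therefore lies in $S^1$.

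**Step 3.** Let $\xi\in\mathfrak g/p^m$ and $\xi'\in\mathfrak g'/p^m$ be gradings of $F$. By Step 2, we can write $\xi'-\xi=u-u'$ with $u\in(\mathfrak g/p^m)\cap{\rm Fil}^1$ and $u'\in(\mathfrak g'/p^m)\cap{\rm Fil}^1$. Then $\xi_0:=\xi+u=\xi'+u'$ is a grading of $F$ in $\mathfrak h/p^m$. Thus $\mathcal D_m(\mathfrak h)=\mathcal D_m(\mathfrak g)\cap\mathcal D_m(\mathfrak g')$. For $m=1$ this set is non-empty.

**Step 4.** Lift $F$ to $\tilde F\in\mathcal D_{m+1}(\mathfrak g)$ and to $\tilde F'\in\mathcal D_{m+1}(\mathfrak g')$. As in the proof of Lemma 4.2, we can choose their gradings $\tilde\xi\in\mathfrak g/p^{m+1}$ and $\tilde\xi'\in\mathfrak g'/p^{m+1}$ so that both lift $\xi_0$. As $\mathfrak s$ is a direct summand, we have $\tilde\xi'-\tilde\xi=p^m(x-x')$ with $x\in\mathfrak g$ and $x'\in\mathfrak g'$. By (4),
$$(1+\tfrac12p^mx)\tilde F=(1+\tfrac12p^mx')\tilde F'.$$
This lift of $F$ belongs to $\mathcal D_{m+1}(\mathfrak g)\cap\mathcal D_{m+1}(\mathfrak g')=\mathcal D_{m+1}(\mathfrak h)$. $\square$

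**4.4. Corollary.** *Let $(G_i,X_i)$, $1\le i\le r$, satisfy (\*). Consider an $\mathbb F$-valued point of $\mathcal N_1\times_{\mathcal M}\cdots\times_{\mathcal M}\mathcal N_r$, with components $y_i$. Let $\mathfrak g_i:=\Lambda_p(\pi_{y_i})$ and $\mathfrak h_j:=\mathfrak g_1\cap\dots\cap\mathfrak g_j$. Suppose that for $2\le j\le r$ the trace form is perfect on $\mathfrak h_j$ and on $\mathfrak h_{j-1}+\mathfrak g_j$. Then the fibre product is smooth over $\mathbb Z$ at this point.*

*Proof:* By Lemma 4.2, the lifts of the point to $W/p^m$ form the set $\bigcap_i\mathcal D_m(\mathfrak g_i)$. By Theorem 4.3 and induction, this set is $\mathcal D_m(\mathfrak h_r)$, and $\mathfrak h_r$ is unobstructed. Thus Lemma 2.4 applies to the complete local ring over $W$. $\square$

## 5. Proof of the Basic Theorem 1.3

We start with a slightly more general form of part (d).

**5.1. Proposition.** *Suppose $p\nmid D$. Then $p>2$. Suppose also that $G=G^{\rm gen}Z$, where $Z$ is a central subtorus whose schematic closure in $\mathbf{GL}(L\otimes\mathbb Z_p)$ is a torus. Then (\*) holds.*

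*Proof:* Let $K$ be a finite extension of $B$ that splits $G$, and let $O$ be its ring of integers. Let $\Lambda:=L\otimes O$ and $\mathfrak g:={\rm Lie}(G_K)\cap\mathfrak{sp}(\Lambda)$. The trace form is perfect on $\mathfrak g$. Thus the $G$-equivariant orthogonal projection $\pi$ maps $\mathfrak{sp}(\Lambda)$ to $\mathfrak g$.

**Step 1.** We call a cocharacter $\lambda$ of $G_K$ a *Hodge cocharacter* if its weights on $V_K$ are $0$ and $1$ and its two eigenspaces are Lagrangian. Let $F$ be the intersection of $\Lambda$ with the weight $1$ space. The element $\xi_\lambda:=2\,d\lambda(1)-1\in\mathfrak g_K$ is a grading of $F_K$.

Let $\xi_0\in\mathfrak{sp}(\Lambda)$ be a grading of $F$. Then $\xi:=\pi(\xi_0)$ equals $\xi_\lambda+u$, with $u\in\mathfrak g_K$ of $\lambda$-weight $1$. Thus $\xi$ is a grading of $F$ that belongs to $\mathfrak g$.

The orthogonal complement of $\mathfrak g\cap{\rm Fil}^1$ in $\mathfrak g$ is $\mathfrak g\cap{\rm Fil}^0$. So the trace form is perfect on the quotient of these two modules. The class of $\xi$ in this quotient is primitive, as $\xi$ is the identity on $F$. But ${\rm Tr}(\xi x)=2\,{\rm Tr}(x|F)$ for all $x\in{\rm Fil}^0$. Hence $p>2$.

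**Step 2.** We call a split torus of $G_K$ *integral* if $\Lambda$ is the sum of its intersections with the weight spaces. Let $S$ be a maximal integral torus that contains $Z_K$. Let $T$ be a split maximal torus that contains $S$. We show that $S=T$.

Let $\lambda$ be a Hodge cocharacter of $T$. In Step 1 we can replace $\xi_0$ by its component of weight $0$ for $S$, which is again an integral grading. Then $u$ is fixed by $S$. The element $g:=\exp(-u/2)\in G(K)$ centralizes $S$ and conjugates $\xi_\lambda$ to $\xi$. Thus $S$ and $g\lambda g^{-1}$ generate an integral torus. By maximality, $g\lambda g^{-1}$ factors through $S$. Hence so does $\lambda$.

The Hodge cocharacters of $T$ include all those in the Galois conjugates of the class defined by $X$. These span a subspace of $X_*(T)_{\mathbb Q}$ which is stable under the Weyl group and has non-zero image in each simple factor of $G^{\rm ad}_K$. The subspace therefore contains all coroots. As $G=G^{\rm gen}Z$, it spans $X_*(T)_{\mathbb Q}$ together with $X_*(Z)$. Thus $S=T$.

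**Step 3.** For a root $\alpha$, let $X_\alpha$ generate the root line of $\mathfrak g$. Some Hodge cocharacter has weight $\pm1$ on $X_\alpha$, so $X_\alpha^2=0$.

Write $X_{-\alpha}=cY$, where $X_\alpha$ and $Y$ are the nilpotent members of an $\mathfrak{sl}_2$-triple. For this triple, $V_K$ is a sum of trivial and standard representations. So $X_\alpha Y$ is a non-zero idempotent. Thus $c$ is an eigenvalue of the integral operator $X_\alpha X_{-\alpha}$, and it divides ${\rm Tr}(X_\alpha X_{-\alpha})$. This trace is a unit, since the form on $\mathfrak g$ is perfect. We can therefore assume that $c=1$.

**Step 4.** The stabilizer of $\Lambda$ in $G(K)$ is bounded, so it fixes a point $o$ of the building of $G^{\rm ad}_K$. It contains $T(O)$ and the residue field is infinite. Hence $o$ lies in the apartment of $T$, cf. [Ti, Subsect. 3.6].

The stabilizer also contains the groups $1+OX_{\pm\alpha}$. Their fixed sets in the apartment are opposite half-apartments with a common wall. Thus $o$ lies on this wall for every $\alpha$, and it is hyperspecial.

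Let $\mathcal G_o$ be the corresponding reductive model. The group $\mathcal G_o(O)$ is generated by $T(O)$ and the groups $1+OX_\alpha$, so it stabilizes $\Lambda$. By [BT, Subsect. 1.7], we get a homomorphism $\mathcal G_o\to\mathbf{GL}(\Lambda)$. As $p>2$, a homomorphism from a reductive group scheme to $\mathbf{GL}(\Lambda)$ that is generically a closed embedding is a closed embedding, cf. [PY, Cor. 1.3]. Schematic closure commutes with flat base change. Thus (\*) holds. $\square$

Taking $Z$ trivial, we get Theorem 1.3 (d).

**5.2. Proof of Theorem 1.3 (a).** By Lemmas 3.3 and 3.2, the map $\mathcal N(k)\to\mathcal M_N(k)$ is injective for both $k=\mathbb C$ and $k=\mathbb F$. Thus the criterion at the end of Subsection 2.2 applies. $\square$

**5.3. Proof of Theorem 1.3 (b).** Suppose $p=2$. If $D\le4$, then $N^2\ge9>2D$. If $D\ge4$, then $N^2>D^2/2\ge2D$. In both cases (b) follows from (a).

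Suppose $p>2$. The scheme $\mathcal N\times_{\mathcal M_N}\mathcal N$ is open in $\mathcal N\times_{\mathcal M}\mathcal N$. Its diagonal is open and smooth over $\mathbb Z_{(p)}$. Let $(y_1,y_2)$ be an $\mathbb F$-valued point off the diagonal. Then $\pi_{y_1}\ne\pi_{y_2}$ by Lemma 3.2. We apply Proposition 3.1 to these two projectors.

Let $l\mid N$. The lattice $\Lambda_l(\pi_{y_1})$ is a direct summand of $\mathfrak s_l$ of smaller rank. By (1), we have $\mathfrak s_l\subset\Lambda_l(\pi_{y_1})+N\mathfrak{sp}(H_l)$. Thus $\mathfrak s_l$ has a basis with one vector in $N\mathfrak{sp}(H_l)$. From (3) we get $N^2\mid\delta$.

As $\delta\le D^2<pN^2$ and $p\nmid N$, the prime $p$ does not divide $\delta$. By (3) and Corollary 4.4, the scheme is smooth at $(y_1,y_2)$.

In particular, the complement of the diagonal has no point of characteristic $p$ unless it has a point of characteristic $0$. This gives the last assertion. $\square$

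**5.4. Proof of Theorem 1.3 (c).** By (d), we have $p>2$. Consider an $\mathbb F$-valued point with components $y_1,\dots,y_r$. Let $\varpi_1:=\pi_{y_1}$. For $j\ge2$, let $\delta_j$ and $\varpi_j$ be the integer and the projector that Proposition 3.1 attaches to the pair $(\varpi_{j-1},\pi_{y_j})$. From (2) we get by induction that
$$D(\varpi_j)\le\delta_j\le D(\varpi_{j-1})D_j\le D_1\cdots D_j<p.$$
Thus $p\nmid\delta_j$. Formula (3) for $l=p$ shows that the hypotheses of Corollary 4.4 hold. $\square$

**5.5. Proof of Theorem 1.3 (e).** Let $p\equiv3\bmod4$, and let $a\ge1$ be prime to $p$. Let $O_a:=\mathbb Z[\sqrt{-a}]$. We take $L=O_a$ and $G=G_a:={\rm Res}_{\mathbb Q(\sqrt{-a})/\mathbb Q}\mathbb G_m$. Then (\*) holds and $D=2a$.

A $\mathbb C$-valued point of $\mathcal N$ is an elliptic curve $E'$, together with an isomorphism $O_a\to{\rm End}(E')$ and an $O_a$-linear isomorphism $O_a/N\to E'[N]$. The action of $O_a$ extends over the normal scheme $\mathcal N$. Over $\mathbb Q$, the morphism $\mathcal N\to\mathcal M_N$ is a closed embedding by Lemma 3.2.

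Let $E$ be the supersingular curve $y^2=x^3-x$ over $\mathbb F$. The ring ${\rm End}(E)$ has the basis
$$1,\quad i,\quad \tfrac12(1+j),\quad \tfrac12(i+ij),\qquad\text{with } i^2=-1,\ j^2=-p,\ ij=-ji.$$
Let $\beta\in{\rm End}(E)$ be such that $\beta^2=-a$ and $\mathbb Z[\beta]$ is a direct summand of ${\rm End}(E)$. By Deuring's theorem, $(E,\beta)$ lifts to a curve in characteristic $0$ with endomorphism ring $O_a$. Thus $(E,\beta)$, together with any $O_a$-linear level structure $\eta$, defines a point of $\mathcal N(\mathbb F)$.

*The bound in (a).* Let $N$ be odd and let $\beta_\pm:=\frac12(ij\pm Ni)$. Both elements satisfy the above conditions with $a=(N^2+p)/4$. They agree on $E[N]$, so one $\eta$ serves for both. We get two points of $\mathcal N(\mathbb F)$ above $(E,\eta)$. They are distinct, because $\beta_+\ne\beta_-$ and $(E,\eta)$ has no non-trivial automorphism. We have $N^2=2D-p$. We now take $p=3$.

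*The bound in (c).* Let $p>3$. The elements $i$ and $\frac12(i+ij)$ satisfy the above conditions with $a_1=1$ and $a_2=(p+1)/4$. Thus $\mathcal N_1\times_{\mathcal M}\mathcal N_2$ has an $\mathbb F$-valued point. It has no point of characteristic $0$, as $O_{a_1}$ and $O_{a_2}$ are not isomorphic. So it is not flat at that point. Finally, $D_1D_2=4a_1a_2=p+1$. $\square$

**5.5.1. Remark.** In the first example, the two points lie over conjugate embeddings of the residue field of $v$. The order of magnitude in (a) is also optimal for the weaker embedding into $\mathcal M_{N,O_{(v)}}$. To see this, take $N$ even and $\beta_\pm=i\pm\frac N2j$. These two elements act in the same way on ${\rm Lie}(E)$, and $pN^2=2D-4$.

## 6. Main results

We fix an embedding $\overline{\mathbb Q}\hookrightarrow\overline B$. Let $Z$ be a special subvariety of $\mathcal M_{N,\overline{\mathbb Q}}$, and let $A$ be a very general complex point of $Z$. We define $D(Z)$ as the discriminant of the Mumford–Tate group of $A$ with respect to $L=H_1(A,\mathbb Z)$.

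**6.1. Main Corollary A.** *Let $Z_1,\dots,Z_r$ be special subvarieties of $\mathcal M_{N,\overline{\mathbb Q}}$, and suppose $p>D(Z_1)\cdots D(Z_r)$. Let $y\in\mathcal M_N(\mathbb F)$ be a specialization of a point of $Z_i$ for every $i$. Then $y$ lifts to a $W$-valued point whose generic fibre lies on all the $Z_i$. In particular, if $\bigcap_i Z_i$ is empty, then no such $y$ exists.*

*Proof:* Let $(G_i,X_i)$ be the pair defined by the generic Mumford–Tate group of $Z_i$. It satisfies (\*) by Theorem 1.3 (d). After composing $\mathcal N_i\to\mathcal M_N$ with a change of level structure, we can assume that $Z_i$ is the image of a connected component of $\mathcal N_{i,\overline{\mathbb Q}}$. Thus $y$ is the image of a specialization $y_i\in\mathcal N_i(\mathbb F)$ of a point of this component.

The fibre product of the $\mathcal N_i$ over $\mathcal M_N$ is open in their fibre product over $\mathcal M$. By Theorem 1.3 (c), the point $(y_1,\dots,y_r)$ lifts to $W$. As $\mathcal N_i$ is smooth, only one component of its geometric generic fibre specializes to $y_i$. So the lift lies on $Z_i$. $\square$

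Now let $S=\Gamma\backslash X^+$ be a connected component of a Shimura variety of abelian type at a neat level. Let $G'$ be its adjoint group, with $\Gamma\subset G'(\mathbb Q)$. We fix a model $\mathcal S$ of $S$, of finite type over the integers of a number field. We also fix a $\Gamma$-stable lattice of ${\rm Lie}(G')$ on which the Killing form is integral.

For a special subvariety $Z$ of $S$, intersect this lattice with the Lie algebra of the generic Mumford–Tate group of $Z$ in $G'$. Let $D'(Z)$ be the absolute discriminant of the Killing form on the intersection.

**6.2. Main Corollary B.** *There is a constant $c$, which depends only on these fixed data, with the following property. Let $Z_1,\dots,Z_r$ be special subvarieties of $S$, and let $p>c^rD'(Z_1)\cdots D'(Z_r)$. If $y\in\mathcal S(\mathbb F)$ is a specialization of a point of each $Z_i$, then it is a specialization of a $\overline B$-valued point of $\bigcap_iZ_i$.*

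*Proof:* There are a pair $(G,X)$ of Hodge type with $G^{\rm ad}=G'$ and a level $N$ such that the image $\tilde S$ of $X^+\times\{1\}$ in ${\rm Sh}_{K(N)}(G,X)$ is a finite étale cover of $S$. We take $N^2\ge2D(G)$, so that $\tilde S$ is a closed subvariety of $\mathcal M_{N,\overline{\mathbb Q}}$.

We enlarge the number field and take $c$ large. We can then assume that $p\nmid N$ and that the closure $\tilde{\mathcal S}$ of $\tilde S$ is a finite étale cover of $\mathcal S$ at $p$. We can also assume that the closure of the connected center $Z^0(G)$ is a torus over $\mathbb Z_p$.

Let $\tilde y\in\tilde{\mathcal S}(\mathbb F)$ lie above $y$. It is a specialization of a point on some component $\tilde Z_i$ of the preimage of $Z_i$. This component is the image of $X_i^+\times\{1\}$ for a subpair $(G_i,X_i)$. Here $G_i$ is the identity component of the preimage in $G$ of a $\Gamma$-conjugate of the generic Mumford–Tate group of $Z_i$. We have $G_i=G_i^{\rm gen}Z^0(G)$.

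Let $h\in X_i^+$. Twisting the trace form and the Killing form by $-{\rm Ad}\,h(\sqrt{-1})$ gives two Euclidean norms. The numbers $D(G_i)$ and $D'(Z_i)$ are squares of covolumes for these norms. On each simple factor of ${\rm Lie}(G')_{\mathbb R}$ the two norms are proportional, with a ratio independent of $h$.

The central part of ${\rm Lie}(G)$ is fixed and is orthogonal to ${\rm Lie}(G')$, and the lattices involved are fixed. Hence $D(G_i)\le cD'(Z_i)$ for $c$ large. By Proposition 5.1, the group $G_i$ satisfies (\*). The proof of Corollary 6.1 now lifts $\tilde y$ to $\bigcap_i\tilde Z_i$. We project this lift to $S$. $\square$

**6.3. Main Corollary C.** *Let $C$ be a smooth, projective curve of genus $g\ge2$ over $\overline{\mathbb Q}$ whose Jacobian $J$ has complex multiplication. Let $D(J)$ be the discriminant of the special point $J$. Suppose the stable reduction of $C$ at some place over $p$ is singular. Then*
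$$p\le2^{2g^2-5g+4}D(J).$$
*If $J$ is simple and $O:={\rm End}(J)$, then we also have $p\le2^{2g^2}|{\rm disc}(O)|$.*

*Proof:* As $J$ has good reduction, the stable reduction of $C$ is of compact type. As it is singular, the reduction of $J$ is a product of principally polarized abelian varieties of dimensions $a,b\ge1$. Such products are parametrized by the group $G_2$ of pairs in $\mathbf{GSp}_{2a}\times\mathbf{GSp}_{2b}$ with equal multipliers. This group satisfies (\*) at all primes.

Write an element of $\mathfrak{sp}_{2a}(\mathbb Z)$ as $\left(\begin{smallmatrix}P&Q\\R&-P^t\end{smallmatrix}\right)$, with $Q$ and $R$ symmetric. The trace form is
$$2\,{\rm Tr}(PP')+{\rm Tr}(QR')+{\rm Tr}(RQ').$$
Its absolute discriminant is $2^{a^2}2^{a(a-1)}$. Thus $D(G_2)=2^{2a^2+2b^2-g}\le2^{2g^2-5g+4}$.

Let $G_1$ be the Mumford–Tate torus of $J$, and suppose $p>D(G_1)D(G_2)$. By Theorem 1.3 (c) and (d), the common reduction lifts to a $W$-valued point of $\mathcal N_1\times_{\mathcal M}\mathcal N_2$. As $\mathcal N_1$ is étale over $\mathbb Z_{(p)}$, the generic fibre of this lift is $J$. But a Jacobian of a smooth curve is indecomposable as a principally polarized abelian variety. This contradiction proves the first bound.

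For the second bound we can assume that $p\nmid2\,{\rm disc}(O)$. We repeat the argument with the torus $G_1$ of those elements $x$ of $O\otimes\mathbb Q$ for which $x\bar x$ is a non-zero scalar. It satisfies (\*), as $O\otimes\mathbb Z_p$ is étale.

Let $O^\pm:=\{x\in O\mid\bar x=\pm x\}$. Then $D(G_1)$ is the absolute discriminant of the trace form of $O$ on $O^-$. The orthogonal sum $O^+\oplus O^-$ has index at most $2^g$ in $O$. The discriminant of the same form on $O^+$ is divisible by $2^g$. Hence $D(G_1)\le2^g|{\rm disc}(O)|$, and
$$p\le2^{2g^2-4g+4}|{\rm disc}(O)|\le2^{2g^2}|{\rm disc}(O)|.\qquad\square$$
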